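\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fr}{\mathfrak}

\begin{document}

\title[$3$-torsion and Malle's conjecture]{$3$-torsion in class groups and Malle's conjecture for $S_4\times S_3\times S_3\times S_3\times A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $3$-torsion in the class group of a quadratic field of discriminant $d$ has size $O(|d|^{19/60+\epsilon})$. This improves on Ellenberg--Venkatesh and Chan--Koymans. As an application we prove Malle's conjecture for $S_4\times S_3^3\times A$, for every abelian group $A$.
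\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Main results}
For a number field $K$ write $h_3(K):=\#\Cl(K)[3]$, and for a fundamental discriminant $d$ write $h_3(d):=h_3(\Q(\sqrt d))$. It is conjectured that $h_3(d)\ll_\epsilon |d|^\epsilon$. The class number formula gives the exponent $1/2$. Pierce \cite{Pi} and Helfgott and Venkatesh \cite{HV} were the first to improve on this, and Ellenberg and Venkatesh \cite{EV} reached $1/3$. That exponent stood from 2007 until 2025, when Chan and Koymans \cite{CK} obtained $0.3193\ldots$, the best value known to us. We lower it to $19/60=0.3166\ldots$.

\begin{theorem}\label{thm:torsion}
For every fundamental discriminant $d$ and every $\epsilon>0$,
\[
h_3(d)\ll_\epsilon |d|^{19/60+\epsilon}.
\]
\end{theorem}

The numerical gain is small, and we remain far from the conjecture. The gain is nevertheless enough to settle a further case of Malle's conjecture \cite{Ma}. For a transitive group $G\subset S_n$, let $N(X,G)$ be the number of degree $n$ fields with Galois group $G$ and absolute discriminant less than $X$. Direct products carry the product action, and abelian groups act regularly.

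\begin{theorem}\label{thm:malle}
Let $A$ be a finite abelian group, and let $G=S_4\times S_3\times S_3\times S_3\times A\subset S_{108|A|}$. Then Malle's conjecture holds for $G$. That is, for some $c(G)>0$,
\[
N(X,G)\sim c(G)X^{1/(27|A|)}.
\]
\end{theorem}

\subsection{Connection to uniformity estimates}
Masri, Thorne, Tsai, and Wang \cite{MTTW}, extending work of Wang \cite{Wa}, proved Malle's conjecture for $S_n\times A$ with $n=3,4,5$. In \cite[Section 1.5]{MTTW} they single out an estimate they would have liked to use: a bound $O(X/q^{1-\epsilon})$, uniform in squarefree $q$, for the number of cubic fields whose discriminant is at most $X$ and divisible by $q$. At $q\asymp X$ this is the conjecture $h_3(d)\ll|d|^\epsilon$.

They avoid the problem by averaging over $q$, which works because only $O(q^\epsilon)$ abelian fields with a given group are ramified exactly at the primes dividing $q$. With several nonabelian factors, the fields may all have the same discriminant, and one needs to know how often that can happen.

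By class field theory, the number of cubic fields of discriminant $df^2$ is
\begin{equation}\label{eq:cft}
\ll_\epsilon h_3(d)f^\epsilon;
\end{equation}
see \cite[Section 3.2]{MTTW} for references. Theorem \ref{thm:torsion} therefore has the following consequence.

\begin{corollary}
There are $O_\epsilon(|\Delta|^{19/60+\epsilon})$ cubic fields of any given discriminant $\Delta$.
\end{corollary}

Our proof of Theorem \ref{thm:malle} needs the new exponent. The computation in Section \ref{sec:tail} fails with $0.3193$ in place of $19/60$.

\subsection{The ranks of cubic twists}
Let $r(d,z)$ be the rank over $\Q$ of the elliptic curve
\[
E_{d,z}:\quad Y^2=X^3+16dz^2 .
\]
Descent by the $3$-isogeny gives $3^{r(d,z)/2}\ll_\epsilon h_3(d)|dz|^\epsilon$. Our main new input says that if $h_3(d)$ is large, then this bound is too big by a power for most $z$, even when $z$ runs only up to a small power of $|d|$.

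\begin{theorem}\label{thm:rank}
Let $m\geq1$ be an integer, let $\delta,\epsilon>0$, and suppose that $1\leq Z^{m+1}\leq |d|^{1/2-\delta}$. Then
\[
\sum_{\substack{1\leq z\leq Z\\ z\ \mathrm{cubefree}}}3^{r(d,z)/2}\ll_{m,\delta,\epsilon}|d|^\epsilon\left(Z+h_3(d)\Big(\frac{|d|^{1/2}}{h_3(d)}\Big)^{1/m}\right).
\]
\end{theorem}

\subsection{Discussion}
The frame of the proof of Theorem \ref{thm:torsion} is that of Chan and Koymans \cite{CK}. If $h_3(d)$ is large, then many pairs of small split primes agree modulo $3$-torsion. This observation, and the use of Scholz reflection to supply the primes, are due to Ellenberg and Venkatesh \cite{EV}; counting such pairs is the method of Heath-Brown and Pierce \cite{HBP}. Each pair gives an integral point on some $E_{d,z}$ with $z$ small. These points are bounded in terms of $r(d,z)$ by the sphere packing method of Helfgott and Venkatesh \cite{HV}. Inserting the isogeny descent bound for $r(d,z)$ leads to the exponent $0.3193\ldots$. We insert Theorem \ref{thm:rank} in its place.

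Theorem \ref{thm:rank} is proved by a second descent. Each descent class gives a binary cubic form $f$, and so a cubic field $K$. If the class comes from a rational point of $E_{d,z}$, then $f(u,v)=zw^3$ is solvable. This forces an ideal of $K$ of norm essentially $z$ into one of a few cosets of $3\Cl(K)$. Obstructions of this kind go back to Selmer \cite{Se}, and Koymans and Smith \cite{KS} have studied how the second descent varies among the cubic twists of a fixed curve.

We need uniformity in $d$, and it comes from two sources. First, by a theorem of Gerth \cite{Ge}, $h_3(K)$ is about as large as $h_3(d)$. (Kl\"uners \cite{Kl} used this fact to count quartic fields.) So the larger $h_3(d)$ is, the stronger the obstruction becomes. Second, in Proposition \ref{prop:coset} we show that a coset of a small subgroup of $\Cl(K)$ contains few small ideals.

\subsection{Notation}
We put $D:=|d|$, and we may always assume that $D$ is large. We write $d'$ for the discriminant of $\Q(\sqrt{-3d})$, so that $d'$ is $-3d$ or $-d/3$. Scholz's reflection theorem states that
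\begin{equation}\label{eq:scholz}
h_3(d)/3\leq h_3(d')\leq 3h_3(d).
\end{equation}
The notation $U\lessapprox V$ means that $U\ll_\epsilon D^\epsilon V$ for every $\epsilon>0$. For example, $C^{\omega(n)}\lessapprox1$ when $C$ is fixed and $n\leq D^{O(1)}$. In a range of summation, $n\sim U$ means $U\leq n<2U$. Logarithms are natural. For a field $K$ of degree at most $3$ with regulator $R_K$, we use the classical bound $\#\Cl(K)R_K\ll_\epsilon|\Disc(K)|^{1/2+\epsilon}$ in the form
\begin{equation}\label{eq:landau}
\#\big(3\Cl(K)\big)\,R_K\ll_\epsilon\frac{|\Disc(K)|^{1/2+\epsilon}}{h_3(K)}.
\end{equation}

\section{Background on class groups}

Our first lemma is a pigeonhole principle that takes account of the units.

\begin{lemma}\label{lem:cells}
Let $K$ be a number field of degree $n\leq3$, and let $\Gamma$ be a subgroup of $\Cl(K)$. The ideals in a given coset of $\Gamma$ can be divided into $O(\#\Gamma\cdot R_K)$ \emph{cells} with the following property. If $\fr a$ and $\fr b$ lie in the same cell, then $\fr a=\gamma\fr b$ for some $\gamma\in K^\times$ all of whose conjugates have absolute value $\asymp(\Nm\fr a/\Nm\fr b)^{1/n}$. The implied constants are absolute.
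\end{lemma}

\begin{proof}
Fix an ideal $\fr c$ in each class. To $\fr a=\beta\fr c$ attach the vector $(\log|\beta|_v-\frac1n\log|\Nm\beta|)_{v\mid\infty}$, which is well defined modulo the logarithmic unit lattice. This lattice has covolume $\asymp R_K$, and its nonzero vectors have length $\gg1$ by Northcott's theorem. So a maximal $1$-separated subset of the quotient torus has $O(R_K)$ points. Sort the ideals by their class and by a nearest point of this subset.
\end{proof}

Next is a weak form of Gerth's theorem \cite{Ge}, for which we give a short proof.

\begin{lemma}\label{lem:gerth}
Let $K$ be a cubic field unramified outside $6d$, with quadratic resolvent $\Q(\sqrt{d'})$. Then $h_3(d)\lessapprox h_3(K)$.
\end{lemma}

\begin{proof}
Take cohomology of the Galois group of the maximal extension of $\Q$ unramified outside $6d\infty$. Let $M=\F_3^3$ be the permutation module on the embeddings of $K$, let $M_0$ be its sum-zero submodule, and let $\chi$ be $\F_3$ twisted by the character of $\Q(\sqrt{d'})$. There are exact sequences
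\[
0\to M_0\to M\to\F_3\to0,\qquad 0\to\F_3\to M_0\to\chi\to0 .
\]
They give
\[
\#H^1(\chi)\leq\#H^2(\F_3)\cdot\#H^1(M_0)\leq3\,\#H^2(\F_3)\cdot\#H^1(M).
\]
By Tate's Euler characteristic formula \cite[(8.7.4)]{NSW}, $\#H^2(\F_3)=\#H^1(\F_3)/3\lessapprox1$. By Shapiro's lemma and class field theory, $\#H^1(M)\ll27^{\omega(6d)}h_3(K)$. Finally, $H^1(\chi)$ contains $\Hom(\Cl(\Q(\sqrt{d'})),\F_3)$, because conjugation inverts ideal classes. Now apply \eqref{eq:scholz}.
\end{proof}

We now reduce the problem to counting integral points, following \cite{EV,HBP}. Let $D^{1/7}\leq P\leq D^{1/2}$. Call $d$ \emph{$P$-split} if at least $P/(5\log P)$ primes $p\sim P$ split in $\Q(\sqrt d)$. Only $O(1)$ primes $p\sim P$ divide $d$, and every other such prime $p\equiv2\pmod3$ splits in exactly one of $\Q(\sqrt d)$ and $\Q(\sqrt{d'})$. Hence \emph{at least one of $d$ and $d'$ is $P$-split}. For $z\geq1$ define
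\[
\mathcal N(d,z):=\#\{(x,y)\in\Z^2:\ y^2=4x^3+dz^2,\ P^2\leq|x|<4P^2,\ \gcd(x,2dz)=1\}.
\]

\begin{lemma}\label{lem:pairs}
There is an absolute constant $C_0$ such that, with $Z:=C_0P^3D^{-1/2}$, every $P$-split $d$ satisfies
\[
\frac{h_3(d)}{D^{1/2}}\lessapprox\frac1P+\frac1{P^2}\sum_{1\leq z\leq Z}\mathcal N(d,z).
\]
\end{lemma}

\begin{proof}
Let $L$ be the number of split primes $p\sim P$, and choose a prime $\fr p$ over each. By Lemma \ref{lem:cells} and \eqref{eq:landau}, the ideals $\fr p^3$ fall into $V\lessapprox D^{1/2}/h_3(d)$ cells. By Cauchy--Schwarz, at least $L^2/V-L$ ordered pairs $\fr p\neq\fr q$ have their cubes in the same cell.

For such a pair, $\fr p^3\bar{\fr q}^3$ has a generator $\alpha=(y+z\sqrt d)/2$ whose conjugates are both $O(P^3)$. Neither $p$ nor $q$ divides $\alpha$. It follows that $z$ is prime to $pq$, and in particular nonzero, so we may take $1\leq z\leq Z$. Taking norms gives $y^2=4x^3+dz^2$ with $x=\pm pq$. Since $x$ determines $\{p,q\}$, we get $L^2/V\leq L+2\sum_z\mathcal N(d,z)$. Divide by $L^2$.
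\end{proof}

\section{Small ideals and the proof of Theorem \ref{thm:rank}}

\subsection{Small ideals in a coset}
Call an integral ideal of a cubic field \emph{simple} if its prime factors are unramified, have degree one, and lie over distinct rational primes. They may occur with any multiplicity.

\begin{proposition}\label{prop:coset}
For each $m\geq1$ there is a constant $c_m>0$ with the following property. Let $K$ be a cubic field with $\Delta:=|\Disc(K)|$, let $\Gamma$ be a subgroup of $\Cl(K)$, and suppose that $Z^{m+1}\leq c_m\Delta^{1/2}$. Then each coset of $\Gamma$ contains
\[
\ll_{m,\epsilon}\Delta^\epsilon\,(\#\Gamma\cdot R_K)^{1/m}
\]
simple ideals of norm at most $Z$.
\end{proposition}

\begin{proof}
Over each rational prime $p\leq Z$ choose one prime of $K$ at random. A simple ideal of norm $n$ is composed of chosen primes with probability at least $3^{-\omega(n)}$. So, at the cost of a factor $O(\Delta^\epsilon)$, it is enough to bound a nonempty set $\mathcal A$ of such ideals which are composed of chosen primes and have norms in one dyadic interval. A product of ideals from $\mathcal A$ is determined by its norm, and two distinct products never differ by a rational factor.

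For $\mathbf a\in\mathcal A^m$ let $\fr n(\mathbf a)$ be the product of the entries. Each product arises from at most $\tau\ll\Delta^\epsilon$ tuples. All the products lie in one coset of $\Gamma$, which we divide into $V\ll\#\Gamma\cdot R_K$ cells by Lemma \ref{lem:cells}. Two products in the same cell differ by an element whose conjugates, and their inverses, are bounded by some $C=C(m)\geq1$. Put
\[
\rho:=\frac{\tau V}{(\#\mathcal A)^m}.
\]
It suffices to show that $\rho\geq1/(2m+3)$.

For an integral ideal $\fr n$, let $W(\fr n)\subset K$ be the $\Q$-span of those elements of $\fr n^{-1}$ whose conjugates are all bounded by $C$. Then $1\in W(\fr n)$, and $W(\fr n)\subset W(\fr n')$ whenever $\fr n\mid\fr n'$. The conjugates of three independent elements of $\fr n^{-1}$ have determinant at least $\Delta^{1/2}/\Nm\fr n$ in absolute value. Taking $c_m<1/(6C^3)$, we conclude that
\begin{equation}\label{eq:dim}
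\dim W(\fr n)\leq2\qquad\text{if }\Nm\fr n\leq Z^{m+1}.
\end{equation}
Write $W(\mathbf a):=W(\fr n(\mathbf a))$.

\emph{Moving within a cell changes $W$.} Choose $\mathbf a\in\mathcal A^m$ uniformly. Then choose $\mathbf a'$ uniformly among the tuples whose product is in the same cell as $\fr n(\mathbf a)$. The tuple $\mathbf a'$ is again uniform on $\mathcal A^m$. If the cell $c$ receives $n_c$ tuples, then
\[
\Pr\big(\fr n(\mathbf a)=\fr n(\mathbf a')\big)\leq\sum_{n_c>0}\frac{n_c}{(\#\mathcal A)^m}\cdot\frac{\tau}{n_c}\leq\rho .
\]
Outside this event $\fr n(\mathbf a')=\gamma\,\fr n(\mathbf a)$, where $\gamma\notin\Q$ and $\gamma^{\pm1}$ have conjugates bounded by $C$. By \eqref{eq:dim},
\[
W(\mathbf a)=\Q+\Q\gamma,\qquad W(\mathbf a')=\Q+\Q\gamma^{-1}.
\]
These planes are different, because $\gamma$ has degree $3$. Hence
\begin{equation}\label{eq:differ}
\Pr\big(\dim W(\mathbf a)=2\big)\geq1-\rho,\qquad \Pr\big(W(\mathbf a)\neq W(\mathbf a')\big)\geq1-\rho .
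\end{equation}

\emph{Replacing one entry does not change $W$.} If two tuples differ in only one entry, then their products have a common multiple of norm at most $Z^{m+1}$. If both spaces $W$ are planes, then by \eqref{eq:dim} they are equal. Now let $\mathbf a$ and $\mathbf b$ be independent uniform tuples, and pass from one to the other an entry at a time. Each of the $m+1$ tuples in this chain is uniform, so $W(\mathbf a)=W(\mathbf b)$ with probability at least $1-(m+1)\rho$. It follows that $W(\mathbf a)$ takes some fixed value with probability at least $1-(m+1)\rho$.

The same is then true of $W(\mathbf a')$, with the same value. Comparing with \eqref{eq:differ} gives $1-\rho\leq2(m+1)\rho$, as required.
\end{proof}

\subsection{The descent}
Let $F=\Q(\sqrt d)$, and let $I(d,z)$ be the image of the map
\[
E_{d,z}(\Q)\to F^\times/F^{\times3},\qquad (X,Y)\mapsto Y+4z\sqrt d .
\]
This map is a homomorphism. Its kernel is the image of the rational points on the $3$-isogenous curve $Y^2=X^3-27\cdot16dz^2$; see \cite[Section 8.4]{Co}. That curve is $E_{d',\kappa z}$, where $\kappa=3$ if $d'=-3d$ and $\kappa=9$ otherwise. The two isogenies compose to multiplication by $3$, so
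\begin{equation}\label{eq:isog}
3^{r(d,z)}\leq\#I(d,z)\cdot\#I(d',\kappa z).
\end{equation}
Both $r(d,z)$ and $I(d,z)$ depend only on $z$ modulo cubes.

\begin{proof}[Proof of Theorem \ref{thm:rank}]
We will show, under the hypothesis of the theorem, that
\begin{equation}\label{eq:images}
\sum_{\substack{z\leq Z\\ z\ \mathrm{cubefree}}}\#I(d,z)\lessapprox Z+h_3(d)\Big(\frac{D^{1/2}}{h_3(d)}\Big)^{1/m}.
\end{equation}
We may apply this also to $(d',9Z)$, with $\delta/2$ in place of $\delta$. The theorem then follows from \eqref{eq:isog}, \eqref{eq:scholz}, and Cauchy--Schwarz.

Let $\Sel\subset F^\times/F^{\times3}$ consist of the classes of elements that generate the cube of an ideal. Then $\#\Sel\leq3h_3(d)$. Elements of $I(d,z)$ have valuation divisible by $3$ at all primes not dividing $2dz$, so $\#I(d,z)\lessapprox\#(I(d,z)\cap\Sel)$. The trivial class contributes the term $Z$ in \eqref{eq:images}. It remains to prove, for each nontrivial $\alpha\in\Sel$, that
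\begin{equation}\label{eq:onealpha}
\#\{z\leq Z\text{ cubefree}:\ \alpha\in I(d,z)\}\lessapprox\big(D^{1/2}/h_3(d)\big)^{1/m}.
\end{equation}

Write $(\alpha)=\fr a^3$, choose a basis $\omega_1,\omega_2$ of $\fr a^{-1}$, and set
\[
f(u,v):=\frac{\alpha\mu^3-\bar\alpha\bar\mu^3}{\sqrt d},\qquad\mu=u\omega_1+v\omega_2 .
\]
This binary cubic form has integer coefficients, and its discriminant is
\[
-27\cdot\frac{(\Nm\alpha)^2}{d^2}\cdot(\omega_1\bar\omega_2-\bar\omega_1\omega_2)^6=-27d .
\]
It is irreducible. Indeed, a rational zero would make $\alpha\mu^3$ a rational number generating the cube of an ideal, hence a cube. Let $\theta$ be a root of $f(x,1)$, and put $K:=\Q(\theta)$. Then $-27d/\Disc(K)$ is the square of an integer. So $|\Disc(K)|\asymp D$, and Lemma \ref{lem:gerth} applies to $K$. Together with \eqref{eq:landau} it gives
\begin{equation}\label{eq:small}
\#\big(3\Cl(K)\big)\,R_K\lessapprox D^{1/2}/h_3(d).
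\end{equation}

Suppose that $\alpha\in I(d,z)$. Then $\alpha\mu^3=Y+4z\sqrt d$ for some $\mu\in F^\times$ and $Y\in\Q$, so $f$ represents $8z$ over $\Q$. After scaling, $f(u,v)=zw^3$ with $u,v$ coprime integers and $w\in\Q^\times$. Consider the integral ideal
\[
\fr b:=(u-\theta v)\,\fr i^{-1},\qquad\text{where }\fr i:=\mathcal O_K+\theta\mathcal O_K .
\]
If $p\nmid6d$, then $f$ has distinct roots in $\mathbb P^1(\overline{\F}_p)$, and $(u:v)$ reduces to at most one of them. So at most one prime over $p$ divides $\fr b$. Such a prime is unramified of degree one, and its exponent is $v_p(f(u,v))$.

We may therefore write $\fr b=\fr t\,\fr z\,\fr w^3$, where $\fr t$ is cubefree and supported over $6d$, and $\fr z$ is simple with norm equal to the prime-to-$6d$ part of $z$. There are $\lessapprox1$ possibilities for $\fr t$, and $\lessapprox1$ values of $z$ for each $\fr z$. Given $\fr t$, the class of $\fr z$ lies in the coset of $3\Cl(K)$ containing $(\fr t\fr i)^{-1}$. Proposition \ref{prop:coset} and \eqref{eq:small} now give \eqref{eq:onealpha}.
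\end{proof}

\section{Proof of Theorem \ref{thm:torsion}}

\subsection{Integral points}
We use the Kabatiansky--Levenshtein bound \cite{KL}, in the form quoted in \cite{HV}. Let $0<\vartheta<90^\circ$. A set of unit vectors in $\R^r$ with mutual angles at least $\vartheta$ has $O_{\vartheta,\epsilon}(e^{(\beta+\epsilon)r})$ elements, where
\[
\beta=(1+s)\log(1+s)-s\log s,\qquad s=\frac{1-\sin\vartheta}{2\sin\vartheta}.
\]
When $\cos\vartheta=3/10$ we have $s=0.024142\ldots$ and
\begin{equation}\label{eq:beta}
\beta=0.11433\ldots<0.11443\ldots=\tfrac5{48}\log3 .
\end{equation}
The next lemma is an instance of the method of \cite{HV}. Since our curves are all twists of one curve, a direct proof is short.

\begin{lemma}\label{lem:packing}
Let $P$ and $Z$ be as in Lemma \ref{lem:pairs}. For $1\leq z\leq Z$,
\[
\mathcal N(d,z)\ll P^{2/5}\big(3^{r(d,z)/2}\big)^{5/24}.
\]
\end{lemma}

\begin{proof}
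Put $k=16dz^2$. For a nonzero point $T=(X,Y)\in E_{d,z}(\Q)$ and a place $v$ of $\Q$, define
\[
\lambda_v(T):=\tfrac16\log\max\big(1,|X^3/k|_v\big).
\]
Over $\overline\Q$, the map $(X,Y)\mapsto(Xk^{-1/3},Yk^{-1/2})$ identifies $E_{d,z}$ with $Y^2=X^3+1$. This has two consequences, both with absolute implied constants. First, the canonical height satisfies $\hat h(T)=\sum_v\lambda_v(T)+O(1)$. Second, for distinct nonzero points $T_1,T_2$,
\begin{equation}\label{eq:ultra}
\lambda_v(T_1-T_2)\geq\min\big(\lambda_v(T_1),\lambda_v(T_2)\big),
\end{equation}
with an error $O(1)$ when $v=\infty$. At finite places this says that the formal group filtration consists of subgroups. At infinity it is the triangle inequality, since $e^{-\lambda_\infty}$ is comparable to the distance from the origin on a fixed complex torus.

A solution $(x,y)$ counted by $\mathcal N(d,z)$ gives the point $T=(4x,4y)$, for which $X^3/k=4x^3/(dz^2)$. As $\gcd(x,dz)=1$, the values $\lambda_p(T)$ at finite places do not depend on the solution, and they sum to $\frac16\log(Dz^2)+O(1)$. As $Dz^2\ll P^6$, we also have $\lambda_\infty(T)=\frac16\log(P^6/(Dz^2))+O(1)$. Hence $\hat h(T)=\log P+O(1)$.

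Choose a prime $\ell\sim P^{2/5}$ not dividing $6k$, and sort the points into $O(P^{2/5})$ classes by their reduction modulo $\ell$. If $T_1\neq T_2$ lie in the same class, then $\lambda_\ell(T_1-T_2)\geq\log\ell$, while $\lambda_\ell(T_i)=0$. Using \eqref{eq:ultra} at the other places, we get
\[
\hat h(T_1-T_2)\geq\tfrac75\log P-O(1).
\]
So the angle between $T_1$ and $T_2$ in $E_{d,z}(\Q)\otimes\R$ has cosine at most $3/10+O(1/\log P)$. The inequality \eqref{eq:beta} is strict, so for large $D$ each class contains $O(3^{5r(d,z)/48})$ points.
\end{proof}

\subsection{Completion of the proof}
Suppose that Theorem \ref{thm:torsion} is false. Then along some sequence of discriminants we have $h_3(d)=D^{1/2-\sigma+o(1)}$, with
\begin{equation}\label{eq:sigma}
\sigma<\tfrac12-\tfrac{19}{60}=\tfrac{11}{60}.
\end{equation}
We have $\sigma\geq1/6$ by \cite{EV}; this is also Lemma \ref{lem:pairs} with $Z<1$. Fix $\xi$ with $\sigma<\xi<11/60$, and take $P=D^\xi$. By \eqref{eq:scholz} we may replace $d$ by $d'$ if necessary, and assume that $d$ is $P$-split. Since $\xi>\sigma$, the term $1/P$ in Lemma \ref{lem:pairs} is negligible, and
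\begin{equation}\label{eq:lower}
\sum_{z\leq Z}\mathcal N(d,z)\geq D^{2\xi-\sigma-o(1)},\qquad Z=D^{3\xi-1/2+o(1)}.
\end{equation}

Since $0<3\xi-1/2<1/20$, Theorem \ref{thm:rank} applies with $m=9$. It gives
\[
\Sigma:=\sum_{\substack{z_0\leq Z\\ z_0\ \mathrm{cubefree}}}3^{r(d,z_0)/2}\leq D^{1/2-8\sigma/9+o(1)} .
\]
Write $z=z_0e^3$ with $z_0$ cubefree. Apply Lemma \ref{lem:packing}, and then H\"older's inequality to the sum over $z_0$. This yields
\[
\sum_{z\leq Z}\mathcal N(d,z)\ll P^{2/5}\sum_{e\geq1}\Big(\frac Z{e^3}\Big)^{19/24}\Sigma^{5/24}\ll P^{2/5}Z^{19/24}\Sigma^{5/24}.
\]
Compare exponents with \eqref{eq:lower}, and let $\xi$ decrease to $\sigma$. We find that
\[
\sigma\leq\frac{2\sigma}5+\frac{19}{24}\Big(3\sigma-\frac12\Big)+\frac5{24}\Big(\frac12-\frac{8\sigma}9\Big),
\]
that is, $\frac{1717}{1080}\sigma\geq\frac7{24}$. But \eqref{eq:sigma} gives
\[
\frac{1717}{1080}\,\sigma<\frac{18887}{64800}<\frac{18900}{64800}=\frac7{24}.
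\]
This contradiction proves Theorem \ref{thm:torsion}. \qed

\section{Proof of Theorem \ref{thm:malle}}

As in \cite{Wa,MTTW}, we combine asymptotics under finitely many local conditions with a tail estimate. We quote two facts about $S_4$-quartic fields $F$.

First, by Bhargava \cite{Bh}, the number of $F$ with $|\Disc(F)|<Y$ and with prescribed completions at finitely many primes is asymptotic to a positive constant times $Y$. The constant is a product of local densities, and the condition $p\,\|\Disc(F)$ has density $p^{-1}+O(p^{-2})$.

Second, for coprime squarefree $q_1,q_2$ prime to $6$, let $N_4(Y;q_1,q_2)$ count the $F$ with $|\Disc(F)|<Y$ whose inertia is generated by a transposition or a $3$-cycle at each $p\mid q_1$, and by a double transposition or a $4$-cycle at each $p\mid q_2$. It is shown in \cite[Section 3.2]{MTTW} that
\begin{equation}\label{eq:mttw}
\sum_{q_1\sim Q_1}\sum_{q_2\sim Q_2}N_4(Y;q_1,q_2)\ll_\epsilon YQ_1^\epsilon Q_2^{-1+\epsilon}.
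\end{equation}

\subsection{An average over multiples}
The following is a variant of the averaging argument in \cite{HBP}.

\begin{lemma}\label{lem:multiples}
If $\gcd(q,6)=1$ and $q\ll Y^{2/3}$, then
\[
\sum_{|d|\asymp Y,\ q\mid d}h_3(d)\ll_\epsilon\frac Yq\cdot Y^{7/24+\epsilon}.
\]
\end{lemma}

\begin{proof}
Take $P=Y^{5/24}$. The map $d\mapsto d'$ preserves divisibility by $q$, so by \eqref{eq:scholz} we may restrict to $P$-split $d$. In the sum of $\mathcal N(d,z)$ over $d$ and $z\leq Z$, the triple $(x,y,z)$ determines $d$. Given $x$ and $z$, we have $y\ll P^3$ and $y^2\equiv4x^3\pmod{qz^2}$. Since $\gcd(x,2qz)=1$, this congruence has $\lessapprox1$ roots. Hence
\[
\sum_d\sum_{z\leq Z}\mathcal N(d,z)\lessapprox P^2\sum_{z\ll P^3Y^{-1/2}}\Big(1+\frac{P^3}{qz^2}\Big)\ll\frac{P^5}{Y^{1/2}}+\frac{P^5}q .
\]
By Lemma \ref{lem:pairs}, the sum in question is $\lessapprox Y^{3/2}/(qP)+P^3+Y^{1/2}P^3/q$. Each of these terms is $O(Y^{31/24}/q)$.
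\end{proof}

\subsection{Index computations}
Put $H:=S_3^3\times A$, of degree $n:=27|A|$. Recall that the index of a permutation is its degree minus its number of cycles. For $h\in H$ write $\iota(h):=\ind(h)/n$. The cycles of $(g,h)\in S_4\times H$ lying over a cycle $c$ of $g$ correspond to the cycles of $h^{|c|}$. Therefore
\begin{equation}\label{eq:index}
\frac{\ind(g,h)}n-\ind(g)=\sum_c\iota\big(h^{|c|}\big),
\end{equation}
where $c$ runs over the cycles of $g$, including its fixed points.

Let $h=(h_1,h_2,h_3,a)\neq1$. Let $J(h)\subset\{1,2,3\}$ be the set of $i$ for which $h_i$ is a transposition, and let $j=\#J(h)$. If $j=0$, then $h$ has no fixed points, so $\iota(h)\geq1/2$. If $j\geq1$, then $h$ and $h^3$ each fix a proportion at most $3^{-j}$ of the points, so $\iota(h)$ and $\iota(h^3)$ are at least $(1-3^{-j})/2$. Thus \eqref{eq:index} is always nonnegative. It is at least $a_j$ if $g=1$, and at least $b_j$ if $g$ is a transposition or a $3$-cycle, where $a_j$ and $b_j$ are given in the table below. Here $\eta:=19/60$.
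\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
j&a_j&b_j&1+j\eta-a_j&j\eta-b_j\\ \hline
0&2&1/2&-1&-1/2\\
1&4/3&2/3&-1/60&-7/20\\
2&16/9&8/9&-13/90&-23/90\\
3&52/27&26/27&13/540&-7/540
\end{array}
\]
In particular, the least index of a nontrivial element of $G$ is $n$, and it is attained only on the class of $((12),1)$. So Malle's conjecture predicts $N(X,G)\sim c(G)X^{1/n}$.

\subsection{The tail estimate}\label{sec:tail}
Up to a constant factor, $N(X,G)$ is the number of surjections $(\phi,\psi):G_\Q\to S_4\times H$ whose associated degree $4n$ algebra has absolute discriminant less than $X$. For a surjection $\psi:G_\Q\to H$, let $N_\psi(X)$ be the number of these with second component $\psi$. Let $q(\psi)$ be the product of the primes $p\nmid6|A|$ at which $\psi$ ramifies.

\begin{proposition}\label{prop:tail}
Uniformly for $B\geq1$,
\[
\sum_{q(\psi)>B}N_\psi(X)\ll X^{1/n}B^{-1/2000}.
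\]
\end{proposition}

\begin{proof}
Let $F$ be the quartic field defined by $\phi$. Factor
\[
q(\psi)=\prod_{J\subset\{1,2,3\}}u_J\,r_J'\,r_J''
\]
according to a generator $(g,h)$ of the inertia group at each prime. With $J=J(h)$, the prime goes into $u_J$ if $g=1$, into $r_J'$ if $g$ is a transposition or a $3$-cycle, and into $r_J''$ otherwise. Restrict to a dyadic box $u_J\sim U_J$, $r_J'\sim R_J'$, $r_J''\sim R_J''$. Put $R_J:=R_J'R_J''$ and $Q:=\prod_JU_JR_J$. In products over $J$ we write $j$ for $\#J$.

The discriminant of the degree $4n$ algebra is divisible by $\Disc(F)^n$, and its valuation at a tame prime is $\ind(g,h)$. So \eqref{eq:index} gives
\[
|\Disc(F)|\leq X^{1/n}\prod_JU_J^{-a_j}(R_J')^{-b_j}.
\]
By \eqref{eq:mttw}, and because $b_j\leq1$, the number of choices for $F$ together with all the $r_J'$ and $r_J''$ is
\begin{equation}\label{eq:countF}
\ll Q^\epsilon X^{1/n}\prod_JU_J^{-a_j}R_J^{-b_j}.
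\end{equation}

Fix such a choice; we now count $\psi$. The quadratic resolvent of its $i$th cubic field has discriminant
\[
d_i=\kappa_i\prod_{J\ni i}u_Jr_J'r_J'',
\]
where $\kappa_i$ lies in a fixed finite set. Given the $u_J$ and $\kappa_i$, there are $O(Q^\epsilon)$ choices for the abelian component of $\psi$ and for the three cubic discriminants. By \eqref{eq:cft} there are then $\ll Q^\epsilon h_3(d_1)h_3(d_2)h_3(d_3)$ choices for $\psi$. Apply Theorem \ref{thm:torsion} three times and sum over the $u_J$. The number of $\psi$ is
\begin{equation}\label{eq:countpsi}
\ll Q^\epsilon\prod_JU_J^{1+j\eta}R_J^{j\eta}.
\end{equation}
Put $U:=\prod_{J\ni1}U_J$ and $R:=\prod_{J\ni1}R_J$. Multiplying \eqref{eq:countF} by \eqref{eq:countpsi} and consulting the table, we see that the box contributes
\begin{equation}\label{eq:box}
\ll Q^\epsilon X^{1/n}\,U^{13/540}R^{-7/540}\Big(\frac Q{UR}\Big)^{-1/60}.
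\end{equation}

If $U^2\leq R$, then $U^{13/540}R^{-7/540}\leq(UR)^{-1/1620}$.

If $U^2>R$, then $R<(UR)^{2/3}$. As the $u_J$ with $1\in J$ vary, $d_1$ runs over discriminants of size $\asymp UR$ that are divisible by the fixed integer $\prod_{J\ni1}r_J'r_J''\asymp R$. Each is taken $O(Q^\epsilon)$ times. So we may bound $h_3(d_1)$ by Lemma \ref{lem:multiples} in place of Theorem \ref{thm:torsion}. This multiplies \eqref{eq:countpsi} and \eqref{eq:box} by $(UR)^{7/24-19/60}=(UR)^{-1/40}$, and $13/540-1/40=-1/1080$.

In both cases the box contributes $O(X^{1/n}Q^{-1/1620+\epsilon})$. Summing over the dyadic boxes with $Q\gg B$ proves the proposition.
\end{proof}

\subsection{Completion of the proof}
Fix $\psi$, and let $\phi$ run over surjections onto $S_4$. The absolute discriminant attached to $(\phi,\psi)$, divided by $|\Disc(F)|^n$, depends only on the completions of $F$ at the finitely many primes where $\psi$ ramifies. By Bhargava's theorem, the number of $\phi$ for which this discriminant is less than $X$ is asymptotic to $c_\psi X^{1/n}$, with $c_\psi>0$.

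If $(\phi,\psi)$ is not surjective, then by Goursat's lemma the quadratic resolvent of $F$ lies in the field cut out by $\psi$. In that case no prime outside a fixed finite set divides $\Disc(F)$ exactly once. Such $F$ have density zero, because $\sum_p1/p$ diverges; compare \cite[Section 4.3]{MTTW}. Thus $N_\psi(X)\sim c_\psi X^{1/n}$.

Surjections $\psi$ exist, and only finitely many have $q(\psi)\leq B$. Proposition \ref{prop:tail} now shows that $\sum_\psi c_\psi$ converges, and that
\[
\lim_{X\to\infty}X^{-1/n}\sum_\psi N_\psi(X)=\sum_\psi c_\psi>0 .
\]
This proves Theorem \ref{thm:malle}. \qed

\begin{thebibliography}{MTTW}

\bibitem[Bh]{Bh} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. \textbf{162} (2005), 1031--1063.

\bibitem[CK]{CK} S. Chan and P. Koymans, \emph{A new pointwise bound for $3$-torsion of class groups}, 2025.

\bibitem[Co]{Co} H. Cohen, \emph{Number Theory, Volume I: Tools and Diophantine Equations}, Graduate Texts in Mathematics 239, Springer, 2007.

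\bibitem[EV]{EV} J. S. Ellenberg and A. Venkatesh, \emph{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. (2007), rnm002.

\bibitem[Ge]{Ge} F. Gerth III, \emph{Ranks of $3$-class groups of non-Galois cubic fields}, Acta Arith. \textbf{30} (1976), 307--322.

\bibitem[HBP]{HBP} D. R. Heath-Brown and L. B. Pierce, \emph{Averages and moments associated to class numbers of imaginary quadratic fields}, Compos. Math. \textbf{153} (2017), 2287--2309.

\bibitem[HV]{HV} H. A. Helfgott and A. Venkatesh, \emph{Integral points on elliptic curves and $3$-torsion in class groups}, J. Amer. Math. Soc. \textbf{19} (2006), 527--550.

\bibitem[KaL]{KL} G. A. Kabatiansky and V. I. Levenshtein, \emph{Bounds for packings on the sphere and in space}, Problemy Peredachi Informatsii \textbf{14} (1978), 3--25.

\bibitem[Kl]{Kl} J. Kl\"uners, \emph{The number of $S_4$-fields with given discriminant}, Acta Arith. \textbf{122} (2006), 185--194.

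\bibitem[KS]{KS} P. Koymans and A. Smith, \emph{Sums of rational cubes and the $3$-Selmer group}, preprint, 2024.

\bibitem[Ma]{Ma} G. Malle, \emph{On the distribution of Galois groups, II}, Experiment. Math. \textbf{13} (2004), 129--135.

\bibitem[MTTW]{MTTW} R. Masri, F. Thorne, W.-L. Tsai, and J. Wang, \emph{Malle's conjecture for $G\times A$, with $G=S_3,S_4,S_5$}, arXiv preprint, 2020.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem[Pi]{Pi} L. B. Pierce, \emph{The $3$-part of class numbers of quadratic fields}, J. London Math. Soc. \textbf{71} (2005), 579--598.

\bibitem[Se]{Se} E. S. Selmer, \emph{The Diophantine equation $ax^3+by^3+cz^3=0$}, Acta Math. \textbf{85} (1951), 203--362.

\bibitem[Wa]{Wa} J. Wang, \emph{Malle's conjecture for $S_n\times A$ for $n=3,4,5$}, Compos. Math. \textbf{157} (2021), 83--121.

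\end{thebibliography}

\end{document}
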